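\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Jac}{Jac}

\title[The $p$-widths of a two-sphere]{The $p$-widths of a two-sphere and the distance between antipodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

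\begin{abstract}
We show that every $p$-width of a centrally symmetric Riemannian two-sphere is at least $2D\lfloor\sqrt p\rfloor$, where $D$ is the least distance between antipodal points. Thus the round metric, whose widths were computed by Chodosh--Mantoulidis, minimizes all the widths at once. Likewise, the round projective plane minimizes every width among all metrics with the same systole. The proof is combinatorial.

For an arbitrary metric on the two-sphere and an arbitrary free involution, we prove the same inequality asymptotically as $p\to\infty$. Equivalently, the area is at least $4D^2/\pi$. This gives the sharp constant in an inequality of Berger.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting and results}
Let $(M,g)$ be a closed Riemannian surface. Its \emph{$p$-widths} $\omega_p(M,g)$, $p\ge1$, are the min-max values of length over topologically nontrivial $p$-parameter families of mod $2$ cycles \cite{Gromov,Guth,MN}. We recall the definition in Section \ref{sec:widths}. The starting point of this paper is the following theorem.

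\begin{theo}[{\cite[Theorem 1.4]{CM}}]\label{theo:CM}
The unit round metric $g_0$ satisfies $\omega_p(\Sp^2,g_0)=2\pi\lfloor\sqrt p\rfloor$ for all $p\geq 1$.
\end{theo}

The upper bound comes from zero sets of polynomials \cite{Aiex}. For the lower bound, Chodosh--Mantoulidis use the sine-Gordon equation to show that the widths are sums of lengths of closed geodesics, and then count geodesics on nearly round spheres. Their theorem determines the constant in the Weyl law of \cite{LMN}: on every closed surface,
\begin{equation}\label{eq:weyl}
\lim_{p\to\infty}p^{-1/2}\,\omega_p(M,g)=\sqrt{\pi\area(M,g)}.
\end{equation}

All the widths have since been found in the following cases:
\begin{itemize}
\item the round projective plane, the round hemisphere, and the Zoll spheres that can be deformed to the round one through Zoll metrics, by Marx-Kuo \cite{MK:RP2,MK:hemi,MK:Zoll};
\item flat tori and their finite quotients, by Sun \cite{Sun}.
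\end{itemize}
In each of these cases the geodesic flow is periodic or flat. Our first main result extends the lower bound in Theorem \ref{theo:CM} to a sharp inequality with no assumption on the curvature or on the geodesic flow. For a continuous involution $\iota$ of $\Sp^2$ without fixed points (a \emph{free involution}), set
\[
D(g,\iota):=\min_{x\in\Sp^2}\dist_g(x,\iota x).
\]

\begin{theo}\label{theo:sphere}
Let $g$ be a Riemannian metric on $\Sp^2$ and let $\iota$ be a free isometric involution. For every $p\ge1$,
\begin{equation}\label{eq:main}
\omega_p(\Sp^2,g)\ge 2D(g,\iota)\lfloor\sqrt p\rfloor .
\end{equation}
Equality holds for infinitely many $p$ if and only if $g$ is round, and then it holds for all $p$.
\end{theo}

The proof of \eqref{eq:main} uses neither phase transitions nor regularity theory. In particular, it gives a new and short proof of Theorem \ref{theo:CM}. On the projective plane the method applies to every metric. Write $\sys(g)$ for the length of the shortest noncontractible loop.

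\begin{theo}\label{theo:RP2}
For every Riemannian metric $g$ on $\RP^2$ and every $p\geq 1$,
\[
\omega_p(\RP^2,g)\ge 2\sys(g)\Big\lfloor\tfrac14\big(1+\sqrt{1+8p}\big)\Big\rfloor .
\]
Equality holds for infinitely many $p$ if and only if $g$ is round, and then it holds for all $p$.
\end{theo}

By \eqref{eq:weyl}, the limit $p\to\infty$ of Theorem \ref{theo:RP2} is Pu's inequality $\area\ge\frac2\pi\sys^2$ \cite{Pu}. So Pu's inequality holds one width at a time.

It is natural to ask whether $\iota$ needs to be an isometry in \eqref{eq:main}. Our second main result says that asymptotically it does not.

\begin{theo}\label{theo:general}
Let $g$ be any Riemannian metric on $\Sp^2$ and let $\iota$ be any free involution. Then $\lim_{p\to\infty}p^{-1/2}\omega_p(\Sp^2,g)\ge 2D(g,\iota)$. Equivalently,
\begin{equation}\label{eq:area}
\area(\Sp^2,g)\ge\frac4\pi\,D(g,\iota)^2 .
\end{equation}
\end{theo}

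Berger \cite{Berger} proved \eqref{eq:area} with $1/2$ in place of $4/\pi$, and Croke \cite{Croke} showed that there is no such inequality on $\Sp^n$ for $n\ge3$. See also \cite{DH} for convex hypersurfaces. The constant $4/\pi$ is attained by the round sphere. To our knowledge, the inequality with this constant was open.

\begin{rema}
When $\iota$ is not an isometry, we do not prove \eqref{eq:main} for each fixed $p$. See Section \ref{sec:open}.
\end{rema}

\subsection{Strategy of the proof of Theorems \ref{theo:sphere} and \ref{theo:RP2}: sign changes along symmetric loops}
By a theorem of Lins \cite{Lins}, a cycle of length less than $2kD$ is crossed fewer than $2k$ times by some $\iota$-invariant loop. This is the only place where the metric matters. It remains to show that a family of cycles with this property cannot be a $k^2$-sweepout (Theorem \ref{theo:BU}).

We remove two growing antipodal slits from the sphere. In each of the resulting annuli a cycle receives a label $(m,n)$. Roughly, it has $2m$ strands running across the annulus and $n$ further strands running around it. The cycles with a given label carry a phase, which lies in $\Sp^1$ if $m>0$ and in $\Sp^0$ if $m=0$. An invariant loop with few crossings forces a label with $m+n<k$ to occur, and the phases of these labels have $k^2$ real coordinates in total.

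The closest earlier argument is that of Sun \cite{Sun}, who bounds the widths of flat tori from below by gluing equivariant maps to $\Sp^0$ and $\Sp^1$ indexed by homology classes. Our definition of $n$ is a discrete version of the barrier functions of Aubry--Mather theory \cite{Mather}.

\subsection{Strategy of the proof of Theorem \ref{theo:general}: nested shortest loops}
Let $\gamma$ be a shortest path between antipodes. For a point $x$, consider the shortest loop through $\gamma(t)$ and $x$ that separates $\gamma([0,t])$ from its antipodal image. We show that those loops which are shorter than $2D$ are nested as $t$ increases. The angle that they make at $x$ is therefore monotone in $t$, and the area formula turns this into \eqref{eq:area}.

Bounding area through the cyclic order of gradients of distance functions is an idea from Ivanov's proof of Pu's inequality \cite{Ivanov}. The principle that antipodes give every short loop an inside appears, for planar graphs, in the work of Seymour--Thomas \cite{ST}.

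\subsection{Organization of the paper}
Section \ref{sec:widths} discretizes sweepouts. Section \ref{sec:BU} contains the combinatorial theorem, from which Theorems \ref{theo:sphere} and \ref{theo:RP2} are deduced in Section \ref{sec:symmetric}. Theorem \ref{theo:general} is proved in Section \ref{sec:general}, which can be read independently. Section \ref{sec:open} lists some open questions.

\section{The $p$-widths and their discretization}\label{sec:widths}

Let $\mathcal Z$ be the space of mod $2$ boundaries $\partial\Omega$ of sets of finite perimeter $\Omega\subset M$, with the flat topology. The map $\Omega\mapsto\partial\Omega$ is a double cover whose deck transformation is complementation. Let $\bar\lambda\in H^1(\mathcal Z;\ZZ_2)$ be its class. A \emph{$p$-sweepout} is a continuous map $\Phi$ from a finite complex to $\mathcal Z$ with $\Phi^*\bar\lambda^p\ne0$ and no concentration of mass \cite{MN}. The \emph{$p$-width} $\omega_p(M,g)$ is the infimum, over all $p$-sweepouts, of the supremum of the lengths of their members.

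A \emph{free complex} is a finite simplicial complex $Y$ with a simplicial involution $y\mapsto\bar y$ without fixed points. A map $F$ from $Y$ to a vector space is \emph{odd} if it is continuous and $F(\bar y)=-F(y)$. We write $\NN=\{0,1,2,\dots\}$.

\begin{lemm}\label{lemm:discrete}
Suppose that $\omega_p(M,g)<L$. There are $L'<L$ and $N_0\in\NN$ with the following property. For every $\eta>0$ there are a free complex $Y$ of dimension at most $N_0$, a triangulation of $M$ with piecewise smooth edges, and a union of faces $\Omega_v$ for each vertex $v$ of $Y$, such that:
\begin{enumerate}
\item there is no odd map $Y\to\RR^p\setminus\{0\}$;
\item $\Omega_{\bar v}$ consists of the faces that are not in $\Omega_v$;
\item $\Per(\Omega_v)<L'$;
\item $\area(\Omega_v\triangle\Omega_{v'})+\Per(\Omega_v\triangle\Omega_{v'})<\eta$ whenever $v,v'$ are adjacent.
\end{enumerate}
\end{lemm}

\begin{proof}
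By \cite[Corollary 2.13]{LMN}, the width can be computed with sweepouts that are continuous in the mass norm. Take such a $p$-sweepout $\Phi$ with lengths less than some $L'<L$. Let $Y$ be the induced double cover of its domain, and let $y\mapsto\Omega_y$ be the lift of $\Phi$. An odd map $Y\to\RR^p\setminus\{0\}$ would exhibit $\Phi^*\bar\lambda$ as a pullback from $\RP^{p-1}$, so (1) holds. By mass continuity, (4) holds for a sufficiently fine invariant triangulation of $Y$.

It remains to make the sets $\Omega_v$ polygonal. They generate a finite partition of $M$ into sets of finite perimeter. By \cite{BCG}, every such partition of a bounded Lipschitz planar domain is an $L^1$-limit of polygonal partitions, with convergence of the length of each interface. This holds for any smooth metric, since the approximation is in the strong $BV$ norm up to diffeomorphisms $C^1$-close to the identity.

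Apply this in each face of a smooth triangulation of $M$ whose edges carry no perimeter. Convergence of the perimeters implies $L^1$-convergence of the traces, so the interfaces created along the edges have total length tending to zero. Define the new $\Omega_v$ as the corresponding unions of pieces of the new partition. Then (2)--(4) hold for a close enough approximation.
\end{proof}

\section{A Borsuk--Ulam theorem for sign changes}\label{sec:BU}

In this section $\iota x=-x$. Fix an $\iota$-invariant triangulation of $\Sp^2$, and draw its dual graph $G$ in $\Sp^2$ in an $\iota$-invariant way. We identify the vertices of $G$ with the faces of the triangulation. A \emph{circuit} is a simple closed walk in $G$. It is \emph{symmetric} if it is $\iota$-invariant. By Brouwer's fixed point theorem, $\iota$ exchanges the two sides of a symmetric circuit.

\begin{theo}\label{theo:BU}
Let $k\ge1$ and let $Y$ be a free complex. For each vertex $v$ of $Y$, let $u_v$ be a $\{\pm1\}$-valued function on the faces, with $u_{\bar v}=-u_v$. Suppose that for each simplex $\sigma$ of $Y$ there is a symmetric circuit on which the functions $u_v$, $v\in\sigma$, agree and change sign fewer than $2k$ times. Then there is an odd map
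\[
Y\to\RR^{k^2}\setminus\{0\}.
\]
If moreover $k$ is even and $u_v\circ\iota=u_v$ for all $v$, there is an odd map $Y\to\RR^{k(k-1)/2}\setminus\{0\}$.
\end{theo}

\subsection{Labels}
Fix a vertex $o$ of the triangulation, and let $\theta$ be the longitude about the axis through $\pm o$. Note that $\theta\circ\iota=\theta+\pi$. A circuit is \emph{essential} if it separates $o$ from $\iota o$. We orient essential circuits so that $\int d\theta=2\pi$.

Choose faces $\tau_0,\dots,\tau_{N-1}$, each adjacent to the next, with $o\in\tau_0$ and $\iota o\in\tau_{N-1}$. Put
\[
T_j:=\{\tau_0,\dots,\tau_j\},\qquad C_j:=T_{j-1}\cup\iota T_{j-1},\qquad C_0:=\emptyset .
\]
If an essential circuit avoids $C_j$, then every face in $T_j$ lies on it or on the side of $o$, and every face in $\iota T_j$ lies on it or on the side of $\iota o$. In particular, it meets every walk between $T_j$ and $\iota T_j$.

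Let $\mathcal Q$ be the set of pairs $q=(\sigma,j)$, where $\sigma$ is a simplex of $Y$ and $0\le j<N$. It has the involution $\bar q=(\bar\sigma,j)$ and the partial order
\[
(\sigma',j')\le(\sigma,j)\iff\sigma'\subset\sigma\text{ and }j'\le j .
\]
Let $G_q$ be the subgraph of $G$ induced by the faces outside $C_j$ on which the functions $u_v$, $v\in\sigma$, agree. Write $u$ for their common value, and $\cro(\beta)$ for the number of sign changes of $u$ along a walk $\beta$ in $G_q$. If $q'\le q$, then $G_q\subset G_{q'}$, with the same signs.

Let $2m(q)$ be the least value of $\cro$ on the essential circuits of $G_q$, or $\infty$ if there are none. The circuits attaining it are called \emph{$q$-minimal}. Assume that $m=m(q)$ is finite. The \emph{excess} of a walk $\beta$ in $G_q$ is
\[
\cro(\beta)-\frac m\pi\int_\beta d\theta .
\]
A closed walk splits into circuits and doubled edges, each of which winds at most once around the axis. Its excess is therefore a nonnegative even integer. So we may define $e_q(x,x')\in\RR\cup\{\infty\}$ as the least excess of a walk in $G_q$ from $x$ to $x'$. This function satisfies the triangle inequality.

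A full turn around a $q$-minimal circuit $c$ has excess zero. Hence, if $z\in c$ and every walk from $x$ to $x'$ meets $c$, then
\begin{equation}\label{eq:split}
e_q(x,x')=e_q(x,z)+e_q(z,x').
\end{equation}
Next, let $c,c'$ be $q$-minimal circuits that both avoid some $C_i$. Say that $c$ \emph{precedes} $c'$ if they meet, or if $c$ separates $c'$ from $o$. One of the two always precedes the other. If $c$ precedes $c'$, then for $z\in c$, $z'\in c'$ and $t\in T_i$,
\begin{equation}\label{eq:precede}
e_q(t,z')=e_q(t,z)+e_q(z,z'),\qquad e_q(z',t)=e_q(z',z)+e_q(z,t).
\end{equation}
For disjoint circuits this is \eqref{eq:split}. For circuits that meet, it holds because $z$ and $z'$ lie on a closed walk of excess zero.

\begin{defi}
Let $q=(\sigma,j)$ have $m(q)<\infty$. Let $i(q)\ge j$ be the largest $i<N$ with $m(\sigma,i)=m(q)$, and set
\[
2n(q):=\min\{e_q(t,b)+e_q(b,t):t\in T_{i(q)},\ b\in\iota T_{i(q)}\}.
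\]
If this is finite, the \emph{label} of $q$ is $(m(q),n(q))\in\NN^2$, and a pair $(t,b)$ attaining the minimum is \emph{optimal} for $q$. We write $\mathcal Q_{m,n}$ for the set of elements with label $(m,n)$.
\end{defi}

For each labelled $q=(\sigma,j)$, choose a $q$-minimal circuit $c_q$ in $G_{(\sigma,i(q))}$ and a face $z_q\in c_q$. Make the same choices for $q$ and $\bar q$. If $q'\le q$ and $m(q')=m(q)$, the definitions give
\begin{equation}\label{eq:monotone}
c_q\text{ is }q'\text{-minimal},\qquad e_{q'}\le e_q,\qquad i(q')\ge i(q).
\end{equation}

\begin{lemm}\label{lemm:parity}
If $u_v\circ\iota=u_v$ for all $v$, then $m+n$ is even for every label $(m,n)$ that occurs.
\end{lemm}

\begin{proof}
Let $q$ have label $(m,n)$. The function $e_q$ is now $\iota$-invariant. Put $\delta(x,x')=e_q(x,x')+e_q(x',x)$, which is even whenever it is finite. Both $c_q$ and $\iota c_q$ are $q$-minimal and avoid $C_{i(q)}$. Let $z$ lie on one of them that precedes the other. By \eqref{eq:split} and \eqref{eq:precede},
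\[
\delta(t,b)=\delta(t,z)+\delta(z,\iota z)+\delta(\iota z,b)\qquad(t\in T_{i(q)},\ b\in\iota T_{i(q)}).
\]
Minimizing and using the symmetry, we find $n=\min_t\delta(t,z)+e_q(z,\iota z)$. A walk from $z$ to $\iota z$ has an even number of sign changes, and $\frac1\pi\int d\theta$ is odd along it. So $e_q(z,\iota z)\equiv m\pmod 2$.
\end{proof}

\subsection{Phases}
Let $|\mathcal Q_{m,n}|$ be the order complex of $\mathcal Q_{m,n}$, i.e., the space of probability measures supported on chains in $\mathcal Q_{m,n}$.

\begin{lemm}\label{lemm:phase}
There is an odd map $\zeta_{m,n}$ from $|\mathcal Q_{m,n}|$ to $\Sp^1\subset\CC$ if $m>0$, and to $\Sp^0\subset\RR$ if $m=0$.
\end{lemm}

\begin{proof}
Let $q_0<\dots<q_r$ be a chain in $\mathcal Q_{m,n}$, and let $(t,b)$ be optimal for $q_r$. Since all the labels are equal, \eqref{eq:monotone} shows that $(t,b)$ is optimal for every $q_l$ and that $e_{q_l}(t,b)$ does not depend on $l$. All the circuits $c_{q_l}$ are $q_0$-minimal and avoid $C_{i(q_r)}$. Writing $z_l=z_{q_l}$, we obtain from \eqref{eq:split} that
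\[
e_{q_l}(t,z_l)+e_{q_l}(z_l,b)=e_{q_0}(t,z_l)+e_{q_0}(z_l,b)<\infty.
\]
As $e_{q_0}\le e_{q_l}$, it follows that
\[
a_l:=e_{q_l}(t,z_l)=e_{q_0}(t,z_l).
\]

Suppose that $m>0$. Put $\zeta(x)=u(x)\exp(-\mathrm{i}m\theta(x))$ for vertices $x$ of $G_{q_0}$. A walk of excess $a$ multiplies $\zeta$ by $\exp(\mathrm{i}\pi a)$. For the measure with weights $\mu_0,\dots,\mu_r$ on our chain, define
\[
\zeta_{m,n}:=\zeta(t)\exp\Big(\mathrm{i}\pi\sum_l\mu_la_l\Big)=\zeta(z_0)\exp\Big(\mathrm{i}\pi\sum_l\mu_l(a_l-a_0)\Big).
\]
By \eqref{eq:precede}, the difference $a_l-a_0$ equals $e_{q_0}(z_0,z_l)$ or $-e_{q_0}(z_l,z_0)$, according to which circuit precedes the other. So the second expression does not depend on the optimal pair. The same pair can be used for every subchain, so the first expression is compatible with passing to faces. This defines a continuous map. It is odd, because passing from $q$ to $\bar q$ changes only the sign of $u$.

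Suppose that $m=0$. Then $e_q$ is symmetric. By \eqref{eq:split}, if $(t,b)$ is optimal for $q$, then $t$ minimizes $e_q(\cdot,z_q)$ over $T_{i(q)}$. Hence $u(t)=(-1)^{e_q(t,z_q)}u(z_q)$ depends only on $q$. This sign is constant along chains, since a chain has a common optimal pair. We take it as the value of $\zeta_{0,n}$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:BU}}
Let $y\in Y$ have barycentric coordinates $y_v$. For $s\in(0,1)$, set
\[
q(y,s):=\Big(\big\{v:y_v\ge(1-s)\max\nolimits_{v'}y_{v'}\big\},\ \lfloor Ns\rfloor\Big)\in\mathcal Q .
\]
This is nondecreasing in $s$. So the image $\mu_y$ of Lebesgue measure under $q(y,\cdot)$ is supported on a chain, and it depends continuously on $y$. Put $\rho=\mu_y(\mathcal Q_{m,n})$ and define
\[
F_{m,n}(y):=\rho\cdot\zeta_{m,n}\big(\rho^{-1}\mu_y|_{\mathcal Q_{m,n}}\big),
\]
with $F_{m,n}(y)=0$ if $\rho=0$. Each $F_{m,n}$ is odd. The maps with $m+n=l$ have $2l+1$ real components in total, so $F:=(F_{m,n})_{m+n<k}$ takes values in $\RR^{k^2}$.

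We claim that $F(y)\ne0$. Take a simplex containing $y$, and let $c$ be the symmetric circuit given by the hypothesis. It is essential, so it contains one of the faces $\tau_j$. Let $j$ be the least such index. By symmetry, $c$ avoids $C_j$ and passes through both $\tau_j$ and $\iota\tau_j$. If $\lfloor Ns\rfloor=j$ and $q=q(y,s)$, then $c\subset G_q$. Therefore $m(q)<\infty$ and
\[
2n(q)\le\cro(c)-2m(q)<2k-2m(q).
\]
Thus $\mu_y$ gives positive mass to some $\mathcal Q_{m,n}$ with $m+n<k$, which proves the claim.

If the $u_v$ are $\iota$-invariant, only even values of $l=m+n$ occur, by Lemma \ref{lemm:parity}. For even $k$ this leaves $1+5+\dots+(2k-3)=k(k-1)/2$ components. \qed

\section{The $p$-widths of centrally symmetric metrics}\label{sec:symmetric}

We use the following min-max theorem for graphs.

\begin{theo}[\cite{Lins}]\label{theo:Lins}
Let $H$ be a finite multigraph embedded in $\RP^2$, all of whose degrees are even. The largest number of edge-disjoint noncontractible circuits in $H$ equals the least number of intersections with $H$ of a noncontractible closed curve that avoids the vertices.
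\end{theo}

\begin{proof}[Proof of Theorem \ref{theo:sphere}]
The quotient $\Sp^2/\iota$ is diffeomorphic to $\RP^2$, so we may assume that $\iota x=-x$. The number $D=D(g,\iota)$ is the systole of the quotient. Let $k=\lfloor\sqrt p\rfloor$ and suppose that $\omega_p<2kD$.

Apply Lemma \ref{lemm:discrete} with $L=2kD$ and a small $\eta$. In its proof we may start from an $\iota$-invariant smooth triangulation, with $\iota$-invariant charts on the faces. After a common refinement, the final triangulation is then $\iota$-invariant and descends to $\RP^2$. Let $u_v$ be $1$ on $\Omega_v$ and $-1$ elsewhere. We verify the hypothesis of Theorem \ref{theo:BU}.

Fix a simplex $\sigma$. Give an edge $e$ of the triangulation the weight $w(e)=0$ if none of the $u_v$, $v\in\sigma$, jumps across $e$, the weight $1$ if all of them do, and the weight $2k$ otherwise. For small $\eta$,
\begin{equation}\label{eq:weighted}
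\sum_e w(e)\length_g(e)\le L'+2kN_0\eta<2kD .
\end{equation}
Form a multigraph $H\subset\RP^2$ with $2w(e)+2w(\iota e)$ parallel copies of the edge $\{e,\iota e\}$. Its degrees are even. By \eqref{eq:weighted} its total length is less than $4kD$, so it has fewer than $4k$ edge-disjoint noncontractible circuits.

By Theorem \ref{theo:Lins}, some noncontractible curve meets $H$ fewer than $4k$ times. The faces that it visits form a noncontractible closed walk in the dual graph, and this walk contains a noncontractible circuit. The lift of that circuit is a symmetric circuit $c$ which crosses edges of total weight less than $2k$.

In particular, $c$ crosses no edge of weight $2k$. So for $v,v'\in\sigma$ the product $u_vu_{v'}$ is constant along $c$, and $u_v$ changes sign fewer than $2k$ times. We must rule out $c\subset\Omega_v\triangle\Omega_{v'}$. Fix a point of $c$, and consider the round circles about it with radii in $(\pi/4,3\pi/4)$. They all meet $c$, since $c$ also contains the antipodal point. If $\eta$ is small in terms of $g$, then by Lemma \ref{lemm:discrete}(4) and the coarea formula one of these circles misses the boundary of $\Omega_v\triangle\Omega_{v'}$ and is not contained in this set. That circle is disjoint from $\Omega_v\triangle\Omega_{v'}$, so $u_v=u_{v'}$ on $c$.

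Theorem \ref{theo:BU} now gives an odd map $Y\to\RR^{k^2}\setminus\{0\}$. Since $k^2\le p$, this contradicts Lemma \ref{lemm:discrete}(1) and proves \eqref{eq:main}.

If equality holds for infinitely many $p$, then $\area(\Sp^2,g)=4D^2/\pi$ by \eqref{eq:weyl}. The quotient then attains equality in Pu's inequality, so it is round \cite{Pu}. The converse is Theorem \ref{theo:CM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:RP2}]
Let $k=2\lfloor\frac14(1+\sqrt{1+8p})\rfloor$. This is the largest even integer with $k(k-1)/2\le p$. Suppose that $\omega_p<k\sys(g)$. Apply Lemma \ref{lemm:discrete} on $\RP^2$ and lift the sets to $\Sp^2$. The lifts are $\iota$-invariant, and their perimeters are bounded by a constant less than $2k\sys(g)$. The previous argument and the last assertion of Theorem \ref{theo:BU} give an odd map $Y\to\RR^{k(k-1)/2}\setminus\{0\}$, a contradiction. The equality case follows as before, using \cite{MK:RP2} for the widths of the round metric.
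\end{proof}

\section{Arbitrary involutions}\label{sec:general}

In this section we prove \eqref{eq:area}, which is equivalent to the asymptotic statement in Theorem \ref{theo:general} by \eqref{eq:weyl}. Scale $g$ so that $D(g,\iota)=1$.

\subsection{Cutting the sphere}
Choose points $P$ and $Q=\iota P$ at distance $1$, and a unit speed minimizing geodesic $\gamma:[0,1]\to\Sp^2$ from $P$ to $Q$. The triangle inequality gives
\begin{equation}\label{eq:far}
\dist(\gamma(s),\iota\gamma(v))\ge1-|s-v| .
\end{equation}
Thus the arc $\iota\gamma$ meets $\gamma$ only at $P$ and $Q$. Put
\[
N_t:=\gamma([0,t]),\qquad S_t:=\iota N_t .
\]

Cutting $\Sp^2$ along $\gamma$ produces a closed disk $\Delta$. We denote its boundary points by $\langle s\rangle$, $-1\le s\le1$, where $\langle s\rangle$ lies over $\gamma(|s|)$. So $\langle0\rangle=P$ and $\langle\pm1\rangle=Q$. We use the same letter for a subset of $\Delta$ and its image in $\Sp^2$, and we regard $S_t$ as an arc in $\Delta$.

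Let $0<t<1$ and $U_t:=\Delta\setminus S_t$. For $x\in U_t$, let $f_t^\pm(x)$ be the infimum of the lengths of paths in $U_t$ from $\langle\pm t\rangle$ to $x$. These functions are locally $1$-Lipschitz. Set
\[
h_t:=f_t^++f_t^-,\qquad k_t:=f_t^--f_t^+ .
\]
A \emph{$t$-loop} is a path in $\Delta$ from $\langle t\rangle$ to $\langle-t\rangle$. Its image in $\Sp^2$ is a closed curve through $\gamma(t)$. Thus $h_t(x)$ is the infimum of the lengths of the $t$-loops in $U_t$ that pass through $x$.

\begin{lemm}\label{lemm:boundary}
If $t\le|s|<1$, then $h_t(\langle s\rangle)=2|s|$ and $k_t(\langle s\rangle)=2t\sign s$.
\end{lemm}

\begin{proof}
By symmetry we may take $s>0$. Since $\gamma$ is minimizing, $f_t^+(\langle s\rangle)=s-t$. Following the boundary through $P$ gives $f_t^-(\langle s\rangle)\le s+t$. Conversely, $S_1$ separates $\langle-t\rangle$ from $\langle s\rangle$ in $\Delta$. So a path between them in $U_t$ passes through $\iota\gamma(v)$ for some $v\in(t,1]$. By \eqref{eq:far}, its length is at least $2-(v-t)-|v-s|\ge s+t$.
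\end{proof}

\begin{lemm}\label{lemm:short}
Let $\lambda$ be a $t$-loop of length $c<2$.
\begin{enumerate}
\item $\dist(\lambda,\iota\lambda)\ge1-c/2$.
\item If $\lambda\subset U_t$, then $\iota\lambda$ lies in the component of $\Sp^2\setminus\lambda$ that contains $Q$, and $\dist(N_t,\iota\lambda)\ge1-c/2$.
\end{enumerate}
\end{lemm}

\begin{proof}
Any two points of $\lambda$ are within distance $c/2$ of each other, which gives (1).

For (2), the set $\iota\lambda\cup S_t$ is path connected, since both parts contain $\iota\gamma(t)$. It contains $Q$ and avoids $\lambda$. This proves the first assertion.

Next, every path in $\Sp^2$ from $N_t$ to $Q$ meets $\lambda$. Indeed, unless it passes through $\gamma(t)$, it has a subpath from $\gamma([0,t))$ to $\gamma((t,1])$ whose interior misses $\gamma$. This subpath lifts to $\Delta$, where its endpoints separate those of $\lambda$ on $\partial\Delta$. It follows that every path from $N_t$ to $\iota\lambda$ meets $\lambda$, and we conclude by (1).
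\end{proof}

By (2), the $t$-loops in $U_t$ of length at most $c<2$ stay in a compact subset of $U_t$. The Arzel\`a--Ascoli theorem then shows that the infimum defining $h_t(x)$ is attained whenever $h_t(x)<2$, and that $\{h_t\le c\}$ is compact. This set is also connected, since it is a union of $t$-loops.

\subsection{The shortest loops are nested}
Call $x\in U_t$ \emph{$t$-regular} if $x\notin\partial\Delta$, $h_t(x)<2$, and $f_t^\pm$ are differentiable at $x$. Fix such a point. We refer to the shortest paths in $U_t$ from $\langle\pm t\rangle$ to $x$ as \emph{legs}.

Away from $P$ a leg is a geodesic of $g$, because $\partial\Delta$ is geodesic away from $P$ and $Q$. A geodesic that is tangent to $\gamma$ runs along $\gamma$. Also, $N_t$ is the only shortest path from $\gamma(t)$ to $P$. So a leg either meets $\partial\Delta$ only at its initial point, or follows $\partial\Delta$ to $P$ and then leaves $\partial\Delta$ for good.

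The final velocity of a leg is $\nabla f_t^\pm(x)$. Tracing the geodesic backwards until it reaches $\partial\Delta$, we see that each of the two legs is unique. If they share a point of $\Delta$ other than $x$, then by uniqueness they share their final segments, and so they coincide from $P$ onwards.

Let $\lambda_t$ be the $t$-loop formed by the two legs. We have shown that its image in $\Sp^2$ is either a Jordan curve or, in the \emph{degenerate} case, an arc traversed twice. Let $O_t$ be the component of $\Delta\setminus\lambda_t$ containing $Q$, and put $B_t:=\Delta\setminus O_t$. Since $O_t\cap\partial\Delta=\{\langle s\rangle:|s|>t\}$, the image of $O_t$ is the component of $\Sp^2\setminus\lambda_t$ containing $Q$. The image of $B_t$ contains $N_t$. It is a closed disk or, in the degenerate case, the arc itself.

Near $x$, the set $B_t$ is a sector bounded by the directions $-\nabla f_t^\pm(x)$. We denote its angle by $2\phi_t(x)\in[0,2\pi)$.

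\begin{lemm}\label{lemm:nested}
If $t<t'$ and $x$ is both $t$-regular and $t'$-regular, then $B_t\subset B_{t'}$. In particular, $\phi_t(x)\le\phi_{t'}(x)$.
\end{lemm}

\begin{proof}
Write $B=B_{t'}$ and $O=O_{t'}$. By Lemma \ref{lemm:short}, $\iota\lambda_{t'}\subset O$. So the connected set $\iota B$ avoids $\lambda_{t'}$ and meets $O$, which means that $\iota B\subset O$. Let $\beta$ be a leg of $\lambda_t$. It starts and ends in $B$.

\textbf{Step 1} ($\beta$ avoids $\iota B$). Suppose not. Among the maximal subarcs of $\beta$ with interior in $O$, let $\alpha$ be the first one that meets $\iota B$. Its endpoints lie on $\lambda_{t'}$. Let $z$ be its initial point, and let $\beta_0$ be the part of $\beta$ up to $z$. Then $\beta_0$ avoids $\iota B$.

Form a $t'$-loop $\lambda$ from $\lambda_{t'}$ by substituting $\alpha$ for the part between the endpoints of $\alpha$. In the degenerate case, make the substitution within one leg. Since $\beta$ is a shortest path in $U_t\supset U_{t'}$, we have
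\[
\length(\lambda)\le\length(\lambda_{t'})<2 .
\]

We claim that the component $O'$ of $\Sp^2\setminus\lambda$ containing $Q$ lies in $O$. In the degenerate case this is clear, as the image of $\lambda$ contains that of $\lambda_{t'}$. Otherwise $\alpha$ divides the Jordan domain $O$ into two Jordan domains. Only one of them has $\gamma(t')$ on its boundary, and that one is bounded by $\lambda$. It contains $Q$, because $\gamma((t',1])$ avoids $\lambda_{t'}\cup\alpha$. This proves the claim.

The path $\iota\beta_0$ avoids $B$. It also avoids $\alpha$, by Lemma \ref{lemm:short}(1) applied to $\lambda_t$. The arc $S_t$ avoids both $\lambda_{t'}$ and $\alpha$. Hence $S_t\cup\iota\beta_0$ joins $Q$ to $\iota z$ in the complement of $\lambda$. By Lemma \ref{lemm:short}(1), the connected set $\iota\lambda$ is disjoint from $\lambda$, and it contains $\iota z$. Therefore $\iota\lambda\subset O'\subset O$. In particular $\iota\alpha$ avoids $B$, contrary to the choice of $\alpha$.

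\textbf{Step 2} ($\beta$ avoids $O$). Since $S_{t'}\subset\iota B$, Step 1 shows that $\beta$ is a shortest path in $U_{t'}$ as well. Once $\beta$ meets a leg of $\lambda_{t'}$, it must follow that leg to $x$, by the uniqueness of the leg. So $\beta$ never enters $O$.

This applies to both legs of $\lambda_t$, and so $O\subset O_t$.
\end{proof}

\subsection{Outer level curves}
For $2t<c<2$, let $W_{t,c}$ be the component of $\Delta\setminus\{h_t\le c\}$ containing $Q$. Let $\Gamma_{t,c}$ be its boundary relative to $\Delta$. Then $h_t=c$ on $\Gamma_{t,c}$.

\begin{lemm}\label{lemm:level}
The set $\Gamma_{t,c}$ is connected and contains $\langle\pm c/2\rangle$. If $x\in\Gamma_{t,c}$ is $t$-regular, then $\phi_t(x)\le\pi/2$.
\end{lemm}

\begin{proof}
Since $\{h_t\le c\}$ is connected, so is $\Delta\setminus W_{t,c}$. Thus $\Gamma_{t,c}$ is the intersection of two continua, $\overline{W_{t,c}}$ and $\Delta\setminus W_{t,c}$, which cover the disk. It is connected because the disk is unicoherent. It contains $\langle\pm c/2\rangle$ by Lemma \ref{lemm:boundary}.

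Let $x\in\Gamma_{t,c}$ be $t$-regular. Its loop $\lambda_t$ lies in $\{h_t\le c\}$, so $W_{t,c}\subset O_t$. Suppose that $\phi_t(x)>\pi/2$. Near $x$, the set $O_t$ is then the open sector of angle less than $\pi$ spanned by the unit vectors $v_\pm=-\nabla f_t^\pm(x)$. We have
\[
dh_t(v_\pm)=-1-g(v_+,v_-)<0 .
\]
So $h_t<c$ on $O_t$ near $x$. This contradicts $x\in\overline{W_{t,c}}$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:general}}
Let $N\geq 4$, $\tau=1/N$ and $t_i=i\tau$. For $1\le i\le N-3$, write $t=t_i$ and $t'=t_{i+1}$, and define
\[
A_i:=\bigcup_{2t'<c<2-2\tau}\Gamma_{t',c},\qquad \Psi_i:=(h_{t'},\,k_{t'}-k_t):U_{t'}\to\RR^2 .
\]
The map $\Psi_i$ is locally Lipschitz. The set $A_i$ is Borel. Indeed, $W_{t',c}=\bigcup_{c'>c}W_{t',c'}$. So a point $x$ with $c=h_{t'}(x)\in(2t',2)$ lies on $\Gamma_{t',c}$ exactly when the infimum of its distances in $\Delta$ to the sets $W_{t',c'}$, over rational $c'\in(c,2)$, is zero.

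By Lemma \ref{lemm:boundary}, $k_{t'}-k_t=\pm2\tau$ at $\langle\pm c/2\rangle$. Since $\Gamma_{t',c}$ is connected, $\Psi_i(A_i)$ contains the rectangle $(2t',2-2\tau)\times[-2\tau,2\tau]$. The area formula gives
\begin{equation}\label{eq:areaformula}
\int_{A_i}|\Jac\Psi_i|\ge4\tau(2-2\tau-2t')=8\tau^2(N-2-i).
\end{equation}

We now bound the Jacobian from above. On $A_i$ we have $h_t\le h_{t'}+2\tau<2$. So almost every $x\in A_i$ is both $t$-regular and $t'$-regular. For such an $x$, put $\phi=\phi_t(x)$ and $\phi'=\phi_{t'}(x)$. Lemmas \ref{lemm:nested} and \ref{lemm:level} give $0\le\phi\le\phi'\le\pi/2$.

The two sectors at $x$ are nested. Moreover, a nondegenerate loop traversed from $\langle t\rangle$ to $\langle-t\rangle$ has $O_t$ on a side that does not depend on $t$. Hence, in a suitable orthonormal basis of $T_x\Sp^2$,
\[
\nabla f^\pm_{t'}=(\cos\phi',\mp\sin\phi'),\qquad \nabla f_t^\pm=(\cos(\mu\mp\phi),\sin(\mu\mp\phi)),
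\]
where $|\mu|\le\delta:=\phi'-\phi$. Using $\sin\phi'=\sin\phi\cos\delta+\cos\phi\sin\delta$, we find
\begin{align*}
|\Jac\Psi_i|&=4\cos\phi'\,(\sin\phi'-\sin\phi\cos\mu)\\
&\le4\cos\phi'\cos\phi\sin\delta\\
&=\sin2\delta+\sin2\phi'-\sin2\phi\le\int_\phi^{\phi'}4\cos^2\psi\,d\psi .
\end{align*}

For almost every $x$, the intervals $[\phi_{t_i}(x),\phi_{t_{i+1}}(x)]$ with $x\in A_i$ lie in $[0,\pi/2]$. By Lemma \ref{lemm:nested} they have disjoint interiors. Therefore
\[
\sum_i\mathbf 1_{A_i}|\Jac\Psi_i|\le\int_0^{\pi/2}4\cos^2\psi\,d\psi=\pi\qquad\text{almost everywhere.}
\]
Integrating over $\Sp^2$ and using \eqref{eq:areaformula}, we obtain
\[
\pi\area(\Sp^2,g)\ge\sum_{i=1}^{N-3}8\tau^2(N-2-i)=\frac{4(N-2)(N-3)}{N^2}.
\]
Letting $N\to\infty$ proves \eqref{eq:area}. \qed

\section{Open questions}\label{sec:open}

\begin{enumerate}
\item \textbf{Non-isometric involutions.} Does \eqref{eq:main} hold for every $p$ and every free involution? The natural annuli to use in Section \ref{sec:BU} would be those bounded by $N_t$ and $\Gamma_{t,c}$ with $c$ close to $2$. The difficulty is that these annuli need not be nested, since $h_t$ need not be monotone in $t$. The area argument does not require this monotonicity.
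\item \textbf{Rigidity.} Does equality in \eqref{eq:area} force $g$ to be round?
\end{enumerate}

\end{document}
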